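\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}^1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Interpolation of non-holomorphic functions]
{Interpolation of non-holomorphic functions and Wilmshurst's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 30E05, 30C55. Secondary: 37F05, 14P10}

\begin{abstract} We prove that a harmonic polynomial $p-\overline q$
with $\deg p=n>\deg q=m\ge1$ has at most $Cm^5n$ zeros. This gives
the linear growth in $n$ conjectured by Wilmshurst and by Lee,
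Lerario and Lundberg. More generally, no semialgebraic function can
be overinterpolated by rational functions. The proofs rest on an
extension to algebraic correspondences of Fatou's bound for the
number of non-repelling fixed points.
\end{abstract}
\maketitle

\section{Introduction}
Let ${\mathcal P}_n$ and ${\mathcal R}_n$ be the sets of polynomials
and of rational functions of degree at most $n$. Given a
complex-valued function $f$ on a set $K\subset\CC$, consider the
number of isolated points of $\{z\in K:\,f(z)=R(z)\}$. We write
$N_K(n)$ for its supremum over $R\in{\mathcal P}_n$, and $N^r_K(n)$
for its supremum over $R\in{\mathcal R}_n$.

Coman and Poletsky \cite{CP} speak of {\it overinterpolation} when
such a count, divided by $n$, tends to infinity. They proved that a
holomorphic function on the unit disk which is overinterpolated by
polynomials on a smaller disk is itself a polynomial. They remarked
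that their methods appear to need holomorphy, and they began the
study of interpolation of arbitrary subsets of $\CC^2$.

Here we deal with functions which are not holomorphic. Zeros of $f-R$
can then have either orientation, and the argument principle does
not count them. The simplest case, $f=\overline q$ with $q$ a
polynomial, is already a well-known problem, going back to
Sheil-Small and Wilmshurst \cite{W}. Our first theorem, proved in
Section \ref{S:anti}, finds the order of growth of $N_K(n)$ in this
case. Throughout the paper $C$ stands for positive absolute
constants, not always the same.

\begin{Theorem}\label{T:harm} Let $p$ and $q$ be polynomials, or
rational functions, of degrees $n>m\ge1$. Then the equation
$p(z)=\overline{q(z)}$ has at most $Cm^5n$ solutions.
\end{Theorem}

For polynomials, Wilmshurst \cite{W} derived the bound $n^2$ from
Bezout's theorem, showed that it is attained when $m=n-1$, and
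conjectured the bound $3n-2+m(m-1)$. Khavinson and \'Swi\c atek
\cite{KS} proved this for $m=1$ by means of complex dynamics, and
Khavinson and Neumann \cite{KN} obtained $5n-5$ for $m=1$ and
rational $p$. Lee, Lerario and Lundberg \cite{LLL} disproved
Wilmshurst's formula for $m=n-3$. They conjectured that the growth in
$n$ is nevertheless linear for each fixed $m$, and proposed the bound
$2m(n-1)+n$. Lundberg \cite{Lu} gave examples with $n\sqrt m$
solutions. To our knowledge, no upper bound of smaller order than
$n^2$ was available for any fixed $m\ge2$, even for the equation
$p(z)=\overline z^2$.

Theorem \ref{T:harm} establishes the linear growth for every $m$. It
does not give the precise bound proposed in \cite{LLL}, and we do not
expect the exponent 5 to be optimal. An elementary example
(Proposition \ref{P:lower}) shows that it cannot be less than 1.

The second theorem, proved in Section \ref{S:semi}, extends the
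linear bound to all semialgebraic functions, continuous or not.

\begin{Theorem}\label{T:semi} Let $S\subset\CC^2={\mathbb R}^4$ be a
semialgebraic set of real dimension at most $2$. There is a constant
$C_S$ such that the intersection of $S$ with the graph of any
$R\in{\mathcal R}_n$, $n\ge1$, has at most $C_Sn$ isolated points. In
particular, $N^r_K(n)=O(n)$ for every semialgebraic function
$f:K\to\CC$.
\end{Theorem}

Bezout's theorem gives only $O(n^2)$ here. At the end of Section
\ref{S:semi} we show that real analytic functions, in contrast, can
be overinterpolated by polynomials at any prescribed rate. So
holomorphy cannot be weakened to real analyticity in the theorem of
Coman and Poletsky.

Both theorems come from a statement about multivalued maps. Let $Y$
be a compact Riemann surface, not necessarily connected. Let
$x,y:Y\to\PP$ be holomorphic maps which are nonconstant, and
different from each other, on every component. They define the
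{\it correspondence} $y\circ x^{-1}$, which has $\deg x$ values at
each point. A {\it fixed point} is a point $a\in Y$ with $x(a)=y(a)$.
Its {\it multiplicity} is the order of $x-y$ at $a$, and its
{\it multiplier} is $(dy/dx)(a)$, both computed in a local coordinate
near $x(a)$. We call it {\it non-repelling} if the multiplier has
modulus at most 1.

\begin{Theorem}\label{T:fix} If $\deg x=d$ and $y$ has at most $\nu$
critical values, $\nu\ge1$, then the number of non-repelling fixed
points, counted with multiplicity, is at most $Cd^2\nu$.
\end{Theorem}

Neither the degree of $y$ nor the genus of $Y$ enters this estimate.
For $d=1$ it is, up to the constant, the classical theorem of Fatou
on which \cite{KS} and \cite{KN} are based. Fatou's argument assigns
a critical value to each attracting fixed point. When $d>1$ a
critical value has infinitely many forward orbits, and the assignment
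need not be injective.

Our proof uses no iteration. Over a disk free of critical values,
all but $O(d)$ branches of $x\circ y^{-1}$ have small area, and such
branches are easy to control. This idea is taken from the work of
Lyubich \cite{Ly} and of Briend and Duval \cite{BD} on inverse
branches. The remaining branches may be extremely close to the
identity, and we make no attempt to count their fixed points one disk
at a time. We enclose all of them in a single region of $Y$ and apply
the argument principle, so that boundary terms arise only on the
controlled branches. The main obstacle is that the critical values
may be spread over arbitrarily many scales. It is dealt with in
Section \ref{S:ann}, and Theorem \ref{T:fix} is proved in Section
\ref{S:fix}.

\section{Estimates on annuli}\label{S:ann}
We write $\Delta(\zeta,t)$ for the open disk with center $\zeta$ and
radius $t$, and we fix
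$$\eps=1/100.$$
The first lemma is a decomposition of a standard kind.

\begin{Lemma}\label{L:dec} Let $V\subset\CC$ consist of $\nu\ge1$
points and let $\delta(\zeta)=\dist(\zeta,V)$. There are fewer than
$2\nu$ disjoint annuli
$$A=\{r<|\zeta-v|<R\},\qquad v\in V,\quad 0\le r<R\le\infty,$$
such that $\frac9{10}|\zeta-v|\le\delta(\zeta)\le|\zeta-v|$ on each
$A$, and the rest of $\CC\setminus V$ is covered by at most $C\nu$
disks of the form $\Delta(\zeta,\eps\delta(\zeta))$.
\end{Lemma}
\begin{proof} For a nonempty $S\subset V$ let
$g(S)=\dist(S,V\setminus S)$, with $g(V)=\infty$. Call $S$ a cluster
if $g(S)>100\diam S$. If two sets $S,S'$ meet and neither contains
the other, then $g(S)\le\diam S'$ and $g(S')\le\diam S$, so they are
not both clusters. Thus any two clusters are nested or disjoint, and
there are fewer than $2\nu$ of them. For each cluster choose
$v_S\in S$ and put
$$A_S=\{10\diam S<|\zeta-v_S|<g(S)/10\}.$$
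The inequalities for $\delta$ on $A_S$ are immediate. If
$S\subsetneq S'$ then $g(S)\le\diam S'$, so
$A_S\subset\Delta(v_{S'},2\diam S')$. If $S\cap S'=\emptyset$ then
$|v_S-v_{S'}|\ge\max\{g(S),g(S')\}$. Hence the annuli are disjoint.

Suppose that $\zeta\notin V$ lies in none of them. Let $v$ be a
nearest point of $V$ and $\delta=\delta(\zeta)$. There is $w\in V$
with $\delta/100\le|w-v|\le100\delta$, since otherwise
$S=V\cap\Delta(v,\delta/100)$ would be a cluster with $\zeta\in A_S$.

Enumerate $V$ as $v_1,\dots,v_\nu$, independently of $\zeta$,
choosing each $v_j$ as far as possible from
$\{v_1,\dots,v_{j-1}\}$. If $t_j$ is this distance, then
$\infty=t_1\ge t_2\ge\dots\ge t_\nu$. Let $k$ be the last index with
$t_k\ge\delta/400$. Every point of $V$, in particular $v$ and $w$,
is within $\delta/400$ of $\{v_1,\dots,v_k\}$. So there are
$i<j\le k$ with $v_i,v_j\in\Delta(\zeta,102\delta)$, and then
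$\delta/400\le t_j\le204\delta$. Consequently $\zeta$ belongs to
$$\{\zeta':\,|\zeta'-v_j|\le Ct_j,\;\delta(\zeta')\ge t_j/204\}.$$
Each of these $\nu-1$ sets is covered by at most $C$ disks of the
required form.
\end{proof}

Now let $A=\{r<|\zeta|<R\}$ with $0<r<R<\infty$, and let $y:U\to A$
be a finite unramified covering. We give $U$ the flat metric
$|dy/y|$, with area element $d\sigma$. A component of degree $k$ is
then a cylinder of circumference $2\pi k$ and length $L=\log(R/r)$.
The distance to its ends is
$$\tau=\min\{\log(|y|/r),\,\log(R/|y|)\}.$$
Let $\omega$ be the spherical area form on $\PP$, with total mass 1.
The point of the next lemma is that its bounds depend neither on $L$
nor on the degree of $y$.

\begin{Lemma}\label{L:cut} Let $x$ be a meromorphic function on $U$
which takes each value in $\PP$ at most $d$ times, counting
multiplicity. Put $f=x/y$, $D=100d$ and
$$E_A=\{|f-1|\le1/10,\;|dx/dy|\ge1/2,\;\tau\ge6D\}.$$
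There is a function $\varphi:U\to[0,1]$, with Lipschitz constant
$1/D$ and vanishing where $\tau\le D$, such that:
\begin{enumerate}
\item[(i)] $\varphi=1$ at all points within distance $1$ of $E_A$;
\item[(ii)] $\nabla\varphi=0$ almost everywhere outside a set
$Z\subset\{\tau\ge D\}$ which is covered by at most $Cd^3$ disks of
radius $1$;
\item[(iii)] $\int_U\varphi\,f^*\omega\le Cd^2$.
\end{enumerate}
\end{Lemma}
\begin{proof} We use the local coordinate $\xi=\log y$ and set
$\beta=d\log x/d\xi$. Let $P$ be the set of zeros and poles of $x$.
It has at most $2d$ points. Distances between different components
are taken to be infinite. We claim that on a component of degree $k$
\begin{equation}\label{e:bloch}
|\beta|\le\frac{8d}{t}\,,\qquad
t=\min\{\tau,\,\pi k,\,\dist(\cdot,P)\}.
\end{equation}
Indeed, the open disk of radius $t(a)$ about a point $a$ is embedded
in $U$, and $\log x$ has a holomorphic branch on it. By Bloch's
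theorem, with Ahlfors' constant \cite{A}, the image of this branch
contains a disk of radius $\frac{\sqrt3}4|\beta(a)|t(a)$. This radius
is at most $\pi d$, for otherwise $x$ would take some value $d+1$
times.

On $E_A$ we have $|\beta|=|dx/dy|/|f|>2/5$, and so $t\le20d$. Call a
component {\it narrow} if $\pi k\le20d$. Then every point of $E_A$
lies in a narrow component or within distance $20d$ of
$P'=P\cap\{\tau\ge5D\}$.

Let $\mathcal N$ be the family of narrow components which meet $E_A$.
We show that
\begin{equation}\label{e:narrow}|{\mathcal N}|\le Cd.\end{equation}
At most $2d$ of them meet $P$. Consider one which does not. On it
$\beta$ is a Laurent series in $e^{\xi/k}$. The constant term
$\alpha$ is real, because $k\alpha$ is the winding number of $x$
around the cylinder. By (\ref{e:bloch}), $|\beta|\le8d/(\pi k)$ on
the two circles $\tau=\pi k$. Cauchy's inequalities give, for
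$\tau\ge D$,
$$|\beta-\alpha|\le\frac{16d}{\pi k}\sum_{j\ge1}e^{-j(D-\pi k)/k}
\le\frac{16d}{\pi(D-\pi k)}<\frac1{10}\,.$$
The component contains a point $a\in E_A$, so $|\alpha|\ge3/10$.
Hence $|\re\beta|\ge1/5$ and $|\im\beta|\le1/10$ wherever
$\tau\ge D$.

Take the arc of length 1 centered at $a$ on which $|y|$ is constant.
On this arc $|\log|f||<1$, so $r<|x|<R$. Through each of its points
passes a segment parallel to the axis of the cylinder, contained in
$\{\tau\ge D\}$ and of length $L-2D\ge5L/6$. (Here $L\ge12D$, as
$E_A\ne\emptyset$.) Along the segment $\log|x|$ is monotone, with
derivative $\re\beta$. Therefore it sweeps out a subinterval of
length at least $L/6$ of $I=[\log r-L,\log R+L]$. It follows that our
component contributes at least $L/30$ to
$$\int_{\{\log|x|\in I\}}|\beta|^2\,d\sigma.$$
This integral is the area, with multiplicity, covered by $x$ in a
cylinder of area $6\pi L$. So it is at most $6\pi Ld$, and
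(\ref{e:narrow}) follows.

Let $\kappa(s)=\min\{1,\max\{s,0\}\}$. Put
$\varphi_1=\kappa(2-\dist(\cdot,P')/D)$. Put
$\varphi_2=\kappa(\tau/D-1)$ on the components in $\mathcal N$, and
$\varphi_2=0$ on the others. The function
$\varphi=\max\{\varphi_1,\varphi_2\}$ has Lipschitz constant $1/D$,
vanishes where $\tau\le D$, and satisfies (i). Let $Z$ be the union
of the closed balls of radius $2D$ about the points of $P'$ and of
the bands $\{D\le\tau\le2D\}$ in the components from $\mathcal N$.
There are at most $Cd$ such pieces, and each is covered by at most
$Cd^2$ unit disks. This proves (ii).

For (iii) we first show that
\begin{equation}\label{e:beta}\int_Z|\beta|\,d\sigma\le Cd^3.
\end{equation}
By (\ref{e:bloch}), on $Z$ we have
$$|\beta|\le8d\Big(\frac1D+\frac1{\pi k}+
\sum_{b\in P:\;\dist(\cdot,b)\le D}\frac1{\dist(\cdot,b)}\Big).$$
The first term in the parentheses has integral at most $Cd^3/D$. A
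piece of $Z$ in a component of degree $k$ has area at most $8\pi kD$,
so the second term has integral at most $CdD$. The third has integral
at most $2d\cdot2\pi D$. This proves (\ref{e:beta}).

As a distribution, $f^*\omega$ is the sum of
$\frac1{4\pi}\nabla^2\log(1+|f|^2)\,d\sigma$ and of unit masses at
the poles of $f$, repeated according to multiplicity. Moreover,
$|\nabla\log(1+|f|^2)|\le2|\beta-1|$. Since $\varphi$ has compact
support, integration by parts yields
$$\int_U\varphi\,f^*\omega\le d+\frac1{2\pi D}\int_Z(1+|\beta|)\,
d\sigma\le Cd^2.\qedhere$$
\end{proof}

\section{Fixed points of correspondences}\label{S:fix}
This section contains the proof of Theorem \ref{T:fix}. Choose a set
$V\subset\CC$ of $\nu$ points which contains the finite critical
values of $y$. We replace $x$ by $M\circ x$, where $M$ is a generic
M\"obius transformation close to the identity. Then
\begin{equation}\label{e:gen}
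x\ne y\quad\mbox{at every point of }y^{-1}(V\cup\{\infty\}).
\end{equation}
By Rouch\'e's theorem, an original non-repelling fixed point of
multiplicity $j$ gives rise to nearby fixed points of total
multiplicity $j$, whose multipliers have modulus less than 2. So it
suffices, assuming (\ref{e:gen}), to bound the number $N$ of zeros of
$x-y$ at which $|dx/dy|\ge1/2$, counted with multiplicity, on
$$Y_0=y^{-1}(\CC\setminus V).$$

The map $y:Y_0\to\CC\setminus V$ is an unramified covering. Let
$\delta=\dist(\cdot,V)$. By (\ref{e:gen}), the ratio
$|x-y|/\delta(y)$ tends to $\infty$ at the points of $y^{-1}(V)$, and
to 1 at the poles of $y$. Hence
$$Y_1=\{a\in Y_0:\,|x(a)-y(a)|\le\delta(y(a))/2\}$$
is compact. Take the annuli of Lemma \ref{L:dec}. We shrink those
with $r=0$ or $R=\infty$ so that all radii become finite and
positive, discarding only parts which do not meet $y(Y_1)$. On each
of the resulting annuli let
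$$\tau(\zeta)=\min\{\log(|\zeta-v|/r),\,\log(R/|\zeta-v|)\},$$
$$\rho(\zeta)=\delta(\zeta)+
\min\{1,\tau(\zeta)\}\,(|\zeta-v|-\delta(\zeta)),$$
and let $\rho=\delta$ elsewhere. The function $\rho$ has Lipschitz
constant at most 2 and satisfies $\delta\le\rho\le\frac{10}9\delta$.
It equals $|\zeta-v|$ where $\tau\ge1$.

We give $Y_0$ the metric $|dy|/\rho(y)$. The area element $d\sigma$,
gradients, and norms of forms refer to this metric. Where
$\tau(y)\ge1$ it is the flat metric of Lemma \ref{L:cut}, with $y-v$
in place of $y$. For $a\in Y_0$ and $0<t\le1/2$, let
$\rho_a=\rho(y(a))$, and let $B(a,t)$ be the component of
$y^{-1}(\Delta(y(a),t\rho_a))$ which contains $a$. It is mapped by
$y$ biholomorphically onto this disk. Finally, put
$$e=\frac{|x-y|}{\rho(y)}\,,\qquad\theta=d\arg(x-y),$$
$$E=\{a\in Y_0:\,e(a)\le10\eps,\;|(dx/dy)(a)|\ge1/2\}\subset Y_1.$$
The zeros which we have to count lie in $E$. The next two lemmas show
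that $\theta$ is under control away from $E$, and that $E$ meets few
sheets.

\begin{Lemma}\label{L:tame} If $e(a)\le\eps$ and
$B(a,\eps)\cap E=\emptyset$, then
$$\int_{B(a,\eps)}|\theta|\,d\sigma\le C.$$
\end{Lemma}
\begin{proof} Write $x=H(y)$ on $B(a,\eps)$, and move along a radius
of the disk $\Delta=\Delta(y(a),\eps\rho_a)$, starting at the center.
As long as $e\le10\eps$ we have $|H'|<1/2$. Hence
$|H(\zeta)-\zeta|\le\frac52\eps\rho_a$, and $e\le3\eps$. So $e$ never
reaches $10\eps$, and these inequalities hold on all of $\Delta$.

The function $w=H(\zeta)-\zeta$ is therefore injective on $\Delta$,
with $|H'-1|\ge1/2$. If $\lambda$ is the Lebesgue measure, our
integral is at most
$$\frac C{\rho_a}\int_\Delta\frac{|H'-1|}{|H-\zeta|}\,d\lambda(\zeta)
\le\frac{2C}{\rho_a}\int_{|w|\le3\eps\rho_a}\frac{d\lambda(w)}{|w|}\,,$$
which is an absolute constant.
\end{proof}

\begin{Lemma}\label{L:few} If $\zeta\in\CC\setminus V$, then at most
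$Cd$ points $a\in y^{-1}(\zeta)$ satisfy
$B(a,\eps)\cap E\ne\emptyset$.
\end{Lemma}
\begin{proof} We use an inequality of Dufresnoy (see
\cite[Theorem 6.1]{H}): if $h$ is meromorphic near the closure of
$\Delta(w_0,t)$ and $s=\int_{\Delta(w_0,t)}h^*\omega<1$, then
$$\Big(\frac{|h'(w_0)|}{1+|h(w_0)|^2}\Big)^2\le\frac{s}{t^2(1-s)}\,.$$
On $B(a,1/2)$ regard $h=(x-\zeta)/\rho(\zeta)$ as a function of
$w=(y-\zeta)/\rho(\zeta)$. If $B(a,\eps)$ meets $E$, there is a point
$w_0$ with $|w_0|<\eps$, $|h(w_0)|<1$ and $|h'(w_0)|\ge1/2$. Taking
$t=1/4$ we get $\int_{B(a,1/2)}h^*\omega\ge1/257$. The sets
$B(a,1/2)$, $a\in y^{-1}(\zeta)$, are disjoint, and
$\int_Yh^*\omega=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fix}] We first construct a
function $\chi$ which equals 1 near $E$. Let $D=100d$. Over each
annulus apply Lemma \ref{L:cut} to $x-v$ and $y-v$, and let
$\varphi$ be the resulting function on $Y_0$, extended by 0. Then
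$\varphi=1$ within distance 1 of every point of $E$ lying over the
part $\{\tau\ge6D\}$ of an annulus.

The part $\{\tau<6D\}$ of an annulus is covered by at most $Cd$ disks
$\Delta(\zeta,\eps\rho(\zeta))$. Together with Lemma \ref{L:dec},
this shows that the rest of $E$ lies over a union of at most $Cd\nu$
such disks. By Lemma \ref{L:few}, it is covered by sets
$$B(a_j,\eps),\qquad1\le j\le J,\qquad J\le Cd^2\nu,$$
where the points $y(a_j)$ take at most $Cd\nu$ distinct values.
Choose Lipschitz functions $0\le\chi_j\le1$ with
$|\nabla\chi_j|\le C$, equal to 1 on $B(a_j,5\eps)$ and to 0 outside
$B_j=B(a_j,10\eps)$. Put
$$\chi=\max\{\varphi,\chi_1,\dots,\chi_J\}.$$
If $B(a,\eps)$ meets $B(a_j,\eps)$, then $a\in B(a_j,5\eps)$. Also,
all points of $B(a,\eps)$ are within distance $2\eps$ of $a$. Hence
\begin{equation}\label{e:off}
\chi(a)<1\quad\Longrightarrow\quad B(a,\eps)\cap E=\emptyset.
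\end{equation}

Fix a smooth function $0\le\psi_0\le1$, equal to 1 on $[0,\eps/2]$
and to 0 on $[\eps,\infty]$, and let $\psi=\psi_0(e)$. The function
$\chi\psi$ is Lipschitz, has compact support in $Y_0$, and vanishes
near the poles of $x$. It is nonnegative, and equals 1 at the zeros
counted by $N$. The form $\theta$ is closed away from the zeros and
poles of $x-y$, and has period $2\pi j$ around a zero of order $j$.
So Stokes' theorem gives
\begin{equation}\label{e:stokes}
2\pi N\le-\int_{Y_0}d(\chi\psi)\wedge\theta\le|I_1|+|I_2|+|I_3|,
\end{equation}
where
$$I_1=\int\psi\,d\chi\wedge\theta,\quad
I_2=\int(\chi-\varphi)\,d\psi\wedge\theta,\quad
I_3=\int\varphi\,d\psi\wedge\theta.$$

The integrand of $I_1$ vanishes almost everywhere outside the set
$T=\{\chi<1,\;e\le\eps\}$. Let $B$ be one of the sets $B_j$, or one
of the unit disks in Lemma \ref{L:cut}(ii). The set $B(a,\eps)$
contains the metric ball of radius $\eps/2$ about $a$. Taking a
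maximal $\eps/2$-separated subset of $B\cap T$, we cover $B\cap T$
by at most $C$ sets $B(a,\eps)$ with $a\in T$. By (\ref{e:off}) and
Lemma \ref{L:tame},
$$\int_{B\cap T}|\theta|\,d\sigma\le C.$$
Since $|\nabla\chi|\le|\nabla\varphi|+\sum_j|\nabla\chi_j|$ almost
everywhere, we obtain
$$|I_1|\le2\nu\cdot\frac{Cd^3}D+CJ\le Cd^2\nu.$$

The form $d\psi\wedge\theta$ is supported in $\{\eps/2\le e\le\eps\}$,
where its norm is at most $C(1+|dx/dy|^2)$. The function
$\chi-\varphi$ takes values in $[0,1]$ and vanishes outside
$\bigcup B_j$, a set of area at most $CJ$. Fix one of the values
$\zeta=y(a_j)$. On the set
$$G_\zeta=\{a\in Y_0:\,e(a)\le\eps,\;|y(a)-\zeta|<10\eps\rho(\zeta)\}$$
we have $|x-\zeta|\le\rho(\zeta)$. As $x$ has degree $d$, it follows
that $\int_{G_\zeta}|dx/dy|^2\,d\sigma\le Cd$. There are at most
$Cd\nu$ values $\zeta$, so
$$|I_2|\le CJ+Cd^2\nu\le Cd^2\nu.$$

To estimate $I_3$, consider the preimage $U$ of one annulus, and let
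$f=(x-v)/(y-v)$. On the support of $\varphi$ in $U$ we have
$$e=|f-1|,\qquad\theta=d\arg(f-1)+d\arg(y-v).$$
The form $d\psi\wedge d\arg(f-1)$ is the pull-back by $f$ of a fixed
smooth 2-form on $\PP$. By Lemma \ref{L:cut}(iii) its contribution to
$I_3$ is at most $Cd^2$ in absolute value. The form $d\arg(y-v)$ is
closed and has norm 1, so by Lemma \ref{L:cut}(ii)
$$\Big|\int_U\varphi\,d\psi\wedge d\arg(y-v)\Big|=
\Big|\int_U\psi\,d\varphi\wedge d\arg(y-v)\Big|\le\frac{Cd^3}D\,.$$
Summing over the annuli we get $|I_3|\le Cd^2\nu$. The theorem now
follows from (\ref{e:stokes}).
\end{proof}

\section{Interpolation of antiholomorphic functions}\label{S:anti}
Theorem \ref{T:harm} is the case of genus 0 of the following result.
As in \cite{KS}, we pass to the second iterate of an antiholomorphic
map, which in our case is multivalued.

\begin{Theorem}\label{T:genus} Let $p,q$ be meromorphic functions of
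degrees $n>m\ge1$ on a connected compact Riemann surface $\Sigma$ of
genus $g$. Then the equation $p=\overline q$ has at most $Cm^5(n+g)$
solutions in $\Sigma$.
\end{Theorem}
\begin{proof} Let $\Sigma'$ be the surface $\Sigma$ with the conjugate
complex structure, so that $\overline p$ and $\overline q$ are
meromorphic on $\Sigma'$. Let $Y$ be the normalization of the complex
curve
$$\{(a,b)\in\Sigma\times\Sigma':\,q(a)=\overline{p(b)}\},$$
and put $x=\overline{q(b)}$, $y=p(a)$. The projection of $Y$ to
$\Sigma'$ has degree $m$, so $\deg x=m^2$. If a component of $Y$
projects to $\Sigma$ and $\Sigma'$ with degrees $k$ and $l$, then
$km=ln>0$. On this component $\deg y=kn>lm=\deg x$, so
$x\not\equiv y$.

The projection of $Y$ to $\Sigma$ is unramified unless $b$ is a
critical point of $p$. Hence each critical value of $y$ has the form
$p(a)$, where either $a$ is a critical point of $p$, or
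$q(a)=\overline{p(b)}$ for a critical point $b$ of $p$. By the
Riemann--Hurwitz formula, $y$ has at most $(m+1)(2n+2g-2)$ critical
values. By Theorem \ref{T:fix} there are at most $Cm^5(n+g)$
non-repelling fixed points.

If $a$ is a solution of $p=\overline q$, then $(a,a)$ lies on our
curve, and every point of $Y$ over $(a,a)$ is a fixed point. In
particular, the number of solutions is finite. After composing $p$
and $\overline q$ with the same M\"obius transformation, we may
assume that they have no common pole. Let $t=dp/dq$. On $Y$ we have
$$\frac{dy}{dx}=t(a)\,\overline{t(b)}.$$
Therefore at most $Cm^5(n+g)$ solutions satisfy $|t|\le1$.

It remains to count the solutions with $1<|t|\le\infty$. The map
$h=p-\overline q:\Sigma\to\PP$ is continuous, and by looking at its
poles we see that its degree is $n-m$. In a punctured neighborhood of
a solution $a$ with $|t(a)|>1$ we have $|p-p(a)|>|q-q(a)|$, so $h$
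has positive local degree at $a$. Hence the number of such solutions
is at most the number of points of $h^{-1}(c)$, for every
sufficiently small $c$. By Sard's theorem we may take $c$ to be a
regular value. Then $h^{-1}(c)$ has $n-m+2N_-$ points, where $N_-$ is
the number of those at which $h$ reverses orientation, that is,
$|t|<1$. Applying the first part of the proof to $p-c$ and $q$, we
get $N_-\le Cm^5(n+g)$.
\end{proof}

Theorem \ref{T:genus} has the following consequence for polynomials
in $z$ and $\overline z$.

\begin{Corollary}\label{C:poly} Let $P(z,w)\not\equiv0$ be a
polynomial of degree at most $n$ in $z$ and at most $m$ in $w$, where
$n\ge m\ge1$. Then $P=P_1P_2$, where $P_1(z,\overline z)$ has at most
$Cm^6n$ zeros and $P_2$ has total degree at most $2m$. In particular,
$P(z,\overline z)$ has at most $Cm^6n$ isolated zeros.
\end{Corollary}
\begin{proof} Let $n_i$ and $m_i$ be the degrees in $z$ and $w$ of
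the irreducible factors of $P$. Let $P_1$ be the product of the
factors with $n_i>m_i$, and $P_2$ the product of the others. Clearly
$\deg P_2\le2m$.

A factor with $m_i=0$ contributes at most $n_i$ zeros. A factor with
$n_i>m_i\ge1$ defines a curve in $\PP\times\PP$ whose normalization
has genus at most $(m_i-1)(n_i-1)$. On it the functions $w$ and $z$
have degrees $n_i$ and $m_i$. By Theorem \ref{T:genus} the equation
$w=\overline z$ has at most $Cm_i^6n_i$ solutions there. Summing over
the factors gives the bound for $P_1$. The last statement follows,
since the zero set of $P_2(z,\overline z)$ has at most $Cm^2$
connected components by Milnor's bound \cite{M}.
\end{proof}

We end this section with a lower bound. It uses two pencils of lines,
as does Wilmshurst's example for $m=n-1$ in \cite{W}.

\begin{Proposition}\label{P:lower} If $n>m\ge1$, there is a
polynomial $p$ of degree $n$ such that the equation
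$p(z)=\overline z^m$ has at least $mn$ solutions.
\end{Proposition}
\begin{proof} Let $u(z)=e^{i\alpha}(z-c)^n$. For generic real
$\alpha$ and complex $c$, the $n$ lines $\im u=0$ cross the $m$ lines
$\im z^m=0$ at $mn$ points different from $0$ and $c$. If
$p=z^m+isu$ with $s>0$, then our equation is equivalent to
$$\im u=0,\qquad2\im z^m+s\re u=0.$$
For $s=0$ this system has $mn$ nondegenerate solutions, and they
persist for small $s$.
\end{proof}

\section{Interpolation of semialgebraic functions}\label{S:semi}
We refer to \cite{BCR} for the basic properties of semialgebraic
sets.

\begin{proof}[Proof of Theorem \ref{T:semi}] In this proof the
implied constants depend only on $S$. The real Zariski closure of $S$
has dimension at most 2. Hence the restrictions to $S$ of the
polynomials of degree at most $k$ on ${\mathbb R}^4$ span a space of
dimension $O(k^2)$. The number of monomials of degree at most $k$ in
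$z,\overline z,w$ exceeds $k^3/6$. So there is a nonzero polynomial
$\Phi$, of some degree $k\ge1$, with $\Phi(z,\overline z,w)=0$ on
$S$.

Let $R\in{\mathcal R}_n$ have denominator $Q$, in lowest terms. We
have to count the isolated points of
$$X=\{z\in\CC:\,Q(z)\ne0,\;(z,R(z))\in S\}.$$
This set is described by the signs of $O(1)$ real polynomials $F_j$
of degree $O(n)$ in $\re z,\im z$. The polynomial
$$P(z,\zeta)=Q(z)^k\,\Phi(z,\zeta,R(z))$$
has degree at most $k(n+1)$ in $z$ and at most $k$ in $\zeta$, and
$P(z,\overline z)=0$ on $X$.

If $P\equiv0$, then $R$ is a root of $\Phi(z,\zeta,\cdot)$ in the
field $\CC(z,\zeta)$. This happens for at most $k$ functions $R$. For
each of them the semialgebraic set $X$ has finitely many isolated
points, and we absorb these numbers in $C_S$.

Otherwise, write $P=P_1P_2$ as in Corollary \ref{C:poly}. The
function $P_1(z,\overline z)$ has $O(n)$ zeros. The zeros of
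$P_2(z,\overline z)$ lie in the zero set $\gamma$ of a nonzero
square-free real polynomial of degree at most $2k$. Apart from $O(1)$
singular points, $\gamma$ is locally a smooth arc contained in one
irreducible component of the corresponding complex curve. By Bezout's
theorem, on such a component each $F_j$ either vanishes identically
or has $O(n)$ zeros. Thus, outside a set of $O(n)$ points, $\gamma$
is locally an arc on which all the $F_j$ have constant signs. A point
of $X$ on such an arc is not isolated. This completes the proof.
\end{proof}

Our last result shows that no bound of this kind holds for real
analytic functions. Holomorphic functions with very many points of
interpolation for infinitely many degrees are well known (see
\cite{CY} and the references there). The construction below is also
lacunary, but by working on a different line at each stage it reaches
all degrees.

\begin{Proposition}\label{P:an} For every increasing sequence
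$\{\Lambda_n\}_{n\ge0}$ there is a real analytic function
$f:\CC\to\CC$ such that $N_K(n)\ge\Lambda_n$ for all $n$, where
$K=\{|z|\le1/2\}$.
\end{Proposition}
\begin{proof} Write $z=s+it$ and let $t_j=2^{-j-2}$. Choose integers
$0=d_0<d_1<\dots$ with $d_{k+1}\ge\Lambda_{d_k}$. We take
$$f=\sum_{k\ge1}c_kT_k(s)\pi_k(t),\qquad
\pi_k(t)=\prod_{0\le j\le k,\;j\ne k-1}(t-t_j),$$
where $c_k\in\CC\setminus\{0\}$, and $T_k$ is a real polynomial of
degree $d_k$ with $d_k$ simple zeros in $(-1/4,1/4)$. Let $f_k$ be
the $k$-th partial sum, and for $k\ge1$ let
$$p_k(z)=\sum_{1\le j<k}c_jT_j(z-it_k)\pi_j(t_k)
\in{\mathcal P}_{d_{k-1}}.$$
On the line $t=t_k$ we have
$f-p_k=c_{k+1}\pi_{k+1}(t_k)T_{k+1}(s)$, with $\pi_{k+1}(t_k)\ne0$.
The restriction of $\partial_t(f_k-p_k)$ to this line is a polynomial
$G_k(s)$ of degree exactly $d_k$, because $\pi_k'(t_k)\ne0$.

We choose the data inductively. Take the zeros of $T_{k+1}$ different
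from those of $G_k$, and choose the argument of $c_{k+1}$ so that
$G_k/c_{k+1}$ is not real at any of them. Then $f_{k+1}-p_k$ has
nonzero Jacobian at its $d_{k+1}$ zeros on the line $t=t_k$. Take
$|c_{k+1}|$ so small that the new term has modulus less than $2^{-k}$
for all complex $s,t$ with $|s|,|t|\le k$, and that each of the
finitely many Jacobians obtained earlier stays larger in modulus than
half of its initial value.

The sum $f$ is then real analytic on $\CC$, and $f-p_k$ has at least
$d_{k+1}$ isolated zeros in $K$. If $d_{k-1}\le n<d_k$, we get
$N_K(n)\ge d_{k+1}\ge\Lambda_{d_k}\ge\Lambda_n$.
\end{proof}

\end{document}
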